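\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cnt}{\mathrm{cnt}}
\newcommand{\ans}{\mathrm{ans}}
\newcommand{\SP}{\mathsf{SignedPeel}}
\newcommand{\HP}{\mathsf{HeavyPeel}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\title{Private Near Neighbor Counting in High Dimensions with Arbitrarily Tight
Radius Approximation and Polylogarithmic Additive Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ points in $\R^d$, the near neighbor counting problem asks for a data
structure that estimates the number of points within distance $r$ of a query,
where points within distance $cr$ may also be counted. Known differentially
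private solutions allow a small relative error and have additive error that is
either exponential in $d$ or of the form $n^{\rho(c)+o(1)}$ with $\rho(c)>0$.
We remove both dependences with two polynomial-time algorithms that satisfy pure
$\epsilon$-differential privacy. For every fixed $c>1$, the first has relative
error $\gamma$ and additive error $O(\log^5 n/(\epsilon\gamma^2))$. For every
fixed $c>3$, the second has additive error $O(\log n/(\epsilon\gamma))$, which is
optimal for constant $\gamma$ and polynomially small failure probability. For
large $c$ it needs only $n^{1+O(1/c^2)}$ preprocessing time and $n^{O(1/c^2)}$
query time, after an initial projection. We also prove that the relative error
cannot be dropped: without it, the additive error must be $n^{\Omega(1)}$ for
some constant $c>1$.
\end{abstract}

\section{Introduction}

Counting the data points near a query is one of the basic operations on a
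geometric data set. Under differential privacy \cite{DMNS}, a curator wants to
publish one summary from which anyone can estimate such counts, for any number of
queries and with no further access to the data. As in non-private similarity
search, the boundary of the query ball is allowed to be fuzzy: points within
distance $r$ should be counted, points beyond distance $cr$ should not, and the
points in between may go either way. Privacy forces an additive error, which
determines the smallest cluster that the summary can detect.

\paragraph{Recent work on private near neighbor counting}
Space partitions give polylogarithmic error in constant dimension, but this error
grows exponentially with $d$ \cite{HY}. General-purpose query release, such as
private multiplicative weights \cite{HR}, has error about $\sqrt n$. Andoni,
Indyk, Mahabadi and Narayanan \cite{AIMN} found a middle ground using locality
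sensitive hashing (LSH). Their $(\epsilon,\delta)$-private structure has relative
error $o(1)$ and additive error $n^{\rho(c)+o(1)}$, where
$\rho(c)=\Theta(1/c^2)$, with no dependence on $d$. Aum\"uller, Boninsegna and
Silvestri \cite{ABS} simplified and extended this construction, with a polynomial
error of the same form. In both works a query adds up $n^{\rho(c)+o(1)}$ buckets
and pays an error for each. To our knowledge, in high-dimensional Euclidean space
neither a polylogarithmic upper bound nor a polynomial lower bound was known for
any constant $c$. This leaves the question
\begin{center}
\textbf{Can an efficient private algorithm count near neighbors in high dimensions\\
with constant $c$ and polylogarithmic additive error?}
\end{center}

\begin{table}[h]
\centering
\caption{Comparison with recent algorithms in high dimensions}
\begin{tabular}{c|c|c|c|c}\hline
Work & Radius factor & Additive error & Privacy & Preprocessing\\\hline
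\cite{AIMN,ABS} & $c>1$ & $n^{\rho(c)+o(1)}$ & $(\epsilon,\delta)$ & $n^{1+o(1)}$\\
Theorem~\ref{thm:tight} & $c>1$ & $O(\log^5 n)$ & $\epsilon$ & $n^{O(1)}$\\
Theorem~\ref{thm:low}(i) & $c>3$ & $O(\log n)$ & $\epsilon$ & $n^{O(1)}$\\
Theorem~\ref{thm:low}(ii) & $c\ge22$ & $O(\log n)$ & $\epsilon$ & $n^{1+O(1/c^2)}$\\\hline
\end{tabular}\\[2pt]
The radius factor, the relative error and the privacy parameters are treated as
constants, and a factor $d$ is omitted from the running times.
\end{table}

\paragraph{Technical contributions:}
We answer the question affirmatively for every $c>1$. A
\emph{$(c,\gamma,E,\beta)$-counter} answers each query with radius factor $c$,
relative error $\gamma$ and additive error $E$, except with probability $\beta$
(Definition~\ref{def:counter}). Our first algorithm allows $c$ to be arbitrarily
close to $1$.

\begin{theorem}\label{thm:tight}
Let $\alpha\in(0,1]$ and $\Lambda=\alpha^{-2}\log(2/\alpha)\log(n/\beta)$. There is
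an $\epsilon$-differentially private $(1+\alpha,\gamma,E,\beta)$-counter with
\[
E=O\!\left(\frac{\Lambda^3\log^2 n}{\epsilon\gamma^2}\right),
\]
preprocessing time $O(nd\Lambda)+e^{O(\Lambda)}$ and query time $O(d\Lambda)$.
\end{theorem}

For fixed $\alpha$ and $\beta=n^{-O(1)}$ this is polynomial time, but both the
degree of the polynomial and the power of the logarithm are large. Our second
algorithm improves on both when $c$ is larger.

\begin{theorem}\label{thm:low}
Fix $c>3$. The following counters exist and are $\epsilon$-differentially private.
\begin{enumerate}
\item[(i)] A $(c,\gamma,O_c(\log(n/\beta)/(\epsilon\gamma)),\beta)$-counter with
preprocessing and query time $d\,(n/\beta)^{O_c(1)}$.
\item[(ii)] If $c\ge22$, $n$ is large enough in terms of $c$, and
$\gamma\ge n^{-1/c^4}$: a $(c,\gamma,O(\log n/(\epsilon\gamma)),n^{-1/c^4})$-counter
with expected preprocessing time $O_c(nd\log n)+n^{1+O(1/c^2)}$ and expected query
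time $O_c(d\log n)+n^{O(1/c^2)}$.
\end{enumerate}
\end{theorem}

For constant $\gamma$ and polynomially small $\beta$, the error in
Theorem~\ref{thm:low} is optimal up to a factor depending on $c$
(Lemma~\ref{lem:logLB}). Like the earlier LSH-based results, ours allow a relative
error. We show that Theorem~\ref{thm:tight} would be false without it.

\begin{theorem}\label{thm:lb}
For infinitely many $n$, and $d=O(\log n)$, every
$(0.1,\,0.1/\sqrt n)$-differentially private $(1.002,0,E,1/(20n))$-counter has
$E\ge n^{1/14}/40$.
\end{theorem}

We do not determine the optimal power of $\log n$ for $c\le3$, and our
preprocessing is slower than that of \cite{AIMN,ABS}.

\paragraph{Moving the exponent out of the error:}
Our starting point is the work of Chaturvedi, Jones and Nguyen \cite{CJN} on locally
private $k$-means. There too, LSH had left a factor $n^a$ in the additive error,
with $a$ vanishing only as the approximation ratio grows. They remove it by giving
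each point to exactly one piece of a privately found decomposition. Centers are
spent only on \emph{heavy} regions, and the \emph{light} remainder is bounded
separately. Their first algorithm finds the pieces by greedily covering
not-yet-covered points on a grid of low dimension. Their second combines heavy and
light cells with LSH.

We carry this idea over to counting. We scan a large family of overlapping sets.
When a set is heavy on the points that remain, we \emph{peel} it, removing its points
from all later tests. The noise on a peeled set is small compared with its size, so
any number of peeled sets contribute only relative error. What is never peeled is
light in every set, and a query pays for it once. Each point is peeled at most once,
which lets us make the privacy cost independent of the number of sets. The polynomial
overhead of LSH therefore appears only in the running time.

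\paragraph{Counting with arbitrarily tight radius approximation:}
Peeling a ball forgets where its points lie inside it, and this loses a factor $3$ in
the radius. Our first algorithm instead maintains a synthetic data set and peels the
balls on which it is \emph{wrong}. It then corrects all of them at once by a
multiplicative update.

\paragraph{Challenges of pure privacy:}
A point also influences the tests that it takes part in without being peeled. Their
total influence is small with high probability, which suffices for
$(\epsilon,\delta)$-privacy but not for pure privacy. In the second algorithm an
extra point only makes tests more likely to fire, and subsampling deals with this.
The first algorithm has tests of both signs. For these we add a very sparse random
vector to the data, which makes the unlikely transcripts private as well.

\paragraph{Related techniques:}
Charging a point only when it is covered goes back to Gupta et al.\ \cite{GLMRT}; see
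also \cite{KMS}. The passage from a one-sided guarantee to pure privacy by subsampling
is due to Ghazi, Kumar and Manurangsi \cite{GKM}. The closest work to
Section~\ref{sec:tight} is the PREM mechanism of Ghazi et al.\ \cite{PREM}. It uses
multiplicative weights to answer a finite family of counting queries with relative
and polylogarithmic additive error under $(\epsilon,\delta)$-privacy. Combined with
our Lemma~\ref{lem:fold}, it would give an $(\epsilon,\delta)$ analogue of
Theorem~\ref{thm:tight}. We give a full proof of the pure version that we need.
Section~\ref{sec:low} uses random Fourier features \cite{RR} and products of Gaussian
filters \cite{ALRW,Chr}; such filters also underlie \cite{AIMN,ABS}.
Theorem~\ref{thm:lb} combines Rubinstein's use of algebraic geometry codes to create
a distance gap \cite{Rub} with a tracing argument in the style of \cite{DSSUV}.

\paragraph{Outline of paper:}
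Section~\ref{sec:prelim} defines the problem and reduces $\R^d$ to a universe of
polynomial size. Sections~\ref{sec:tight} and~\ref{sec:low} describe and analyse the
two algorithms. Section~\ref{sec:lb} contains the lower bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Problem definition}

A data set $D$ is a multiset of at most $n$ points of $\R^d$, where $n\ge4$ is public.
We scale so that $r=1$ and write $\cnt(q,s)=|\{x\in D:\|x-q\|\le s\}|$. A point $x$ is
\emph{near} $q$ if $\|x-q\|\le1$, and \emph{far} from $q$ if $\|x-q\|>c$.

\begin{definition}[Near neighbor counting]\label{def:counter}
A $(c,\gamma,E,\beta)$-counter is a randomized algorithm that maps $D$ to a data
structure such that, for every fixed $D$ and $q\in\R^d$, with probability at least
$1-\beta$,
\[
(1-\gamma)\,\cnt(q,1)-E\le\ans(q)\le(1+\gamma)\,\cnt(q,c)+E .
\]
\end{definition}

\begin{definition}[Differential privacy, \cite{DMNS}]
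An algorithm $A$ is $(\epsilon,\delta)$-differentially private (DP) if
$P(A(D)\in O)\le e^\epsilon P(A(D')\in O)+\delta$ for every event $O$ and all $D,D'$
that differ by adding or removing one point. If $\delta=0$ it is $\epsilon$-DP.
\end{definition}

Privacy applies to the whole data structure, so queries are free. We use the standard
fact that the $\epsilon$ parameters of adaptively composed algorithms add up. In the
upper bounds we assume $\epsilon\le1$, $1/n\le\gamma\le1/2$ and $\beta\le1/2$. Running
times are for a real RAM that samples exactly from standard distributions. For a
vector $y$ and a set $B$ of coordinates, $y(B)=\sum_{x\in B}y(x)$.

\subsection{Dimension reduction to a cyclic group}

\begin{lemma}[Johnson--Lindenstrauss, \cite{JL}]\label{lem:JL}
For $\zeta,\beta'\in(0,1/2)$ and some $k=O(\zeta^{-2}\log(1/\beta'))$, a suitably
scaled Gaussian matrix $\Psi\in\R^{k\times d}$ satisfies
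$(1-\zeta)\|v\|\le\|\Psi v\|\le(1+\zeta)\|v\|$ with probability at least $1-\beta'$,
for each fixed $v$.
\end{lemma}

In dimension $O(\log n)$, a ball contains polynomially many points of a fine grid. The
grid itself is infinite, so we fold it onto a cyclic group in a way that turns all
balls into translates of one set.

\begin{lemma}[Folding]\label{lem:fold}
Let $\alpha$ and $\Lambda$ be as in Theorem~\ref{thm:tight}. There are an integer $N$
with $n\le N\le e^{O(\Lambda)}$, a random map $\pi:\R^d\to\Z_N$ and a random set
$Y\subseteq\Z_N$, all independent of the data, with the following property. For fixed
$D$ and $q$, with probability at least $1-\beta/2$, every $x\in D$ satisfies:
\begin{enumerate}
\item If $\|x-q\|\le1$ then $\pi(x)-\pi(q)\in Y$.
\item If $\|x-q\|>1+\alpha$ then $\pi(x)-\pi(q)\notin Y$.
\item If $\|x-q\|>3+3\alpha$ then $\pi(x)-\pi(q)\notin Y+Y-Y$.
\end{enumerate}
Evaluating $\pi$ takes time $O(d\Lambda)$, and constructing $Y$ takes time
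$e^{O(\Lambda)}$.
\end{lemma}

\begin{proof}
Take $\Psi$ with $\zeta=\alpha/8$ and $\beta'=\beta/(4n)$, and condition on its
guarantee for all the vectors $x-q$. Let $s=\alpha/(4\sqrt k)$ and let $g(x)\in\Z^k$ be
a nearest integer vector to $\Psi x/s$, so that $\|sg(x)-\Psi x\|\le\alpha/8$. In the
three cases, $s\|g(x)-g(q)\|$ is respectively at most $1+3\alpha/8$, more than
$1+\alpha/2$, and more than $3+2\alpha$.

Let $\mathcal B=\{b\in\Z^k:s\|b\|\le1+\alpha/2\}$. The cubes of side $s$ centered at
the points of $s\mathcal B$ have disjoint interiors and lie in a ball of radius $2$.
That ball has volume at most $(2\sqrt{2\pi e/k})^k$, so $|\mathcal B|\le(34/\alpha)^k$.
Put $N=\lceil48n|\mathcal B|^3/\beta\rceil$, draw $\omega$ uniformly from $[0,1)^k$,
and define
\[
h(v)=\lfloor N\langle\omega,v\rangle\rfloor\bmod N,\qquad
\pi(x)=h(g(x)),\qquad Y=h(\mathcal B)+\{0,1\}.
\]
Since $\lfloor a+a'\rfloor-\lfloor a\rfloor-\lfloor a'\rfloor\in\{0,1\}$, statement 1
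holds for every $\omega$.

If statement 2 fails for $x$, then for some $b\in\mathcal B$ the nonzero integer vector
$v=g(x)-g(q)-b$ has $N\langle\omega,v\rangle\in(-2,2)$ modulo $N$. If statement 3 fails,
then for some $b_1,b_2,b_3\in\mathcal B$ the nonzero vector $v=g(x)-g(q)-b_1-b_2+b_3$
has $N\langle\omega,v\rangle\in(-4,4)$ modulo $N$. For a nonzero integer vector $v$,
$\langle\omega,v\rangle$ is uniform modulo $1$. These failures therefore have total
probability at most $12n|\mathcal B|^3/N\le\beta/4$.
\end{proof}

\section{Private counting with arbitrarily tight radius approximation}\label{sec:tight}

After folding, the data is a histogram $y$ on a universe $U$ of size $N\ge4$, and the
queries form a family $\mathcal F$ of $M$ subsets of $U$. In this section we approximate
$y(f)$ for all $f\in\mathcal F$ simultaneously. Only the final proof uses the geometry.

\subsection{Pseudo-code and algorithm description}

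The algorithm has $I$ phases of $T$ rounds each. Its parameters are
\begin{gather*}
\eta=\frac\gamma4,\qquad I=\lceil\log_2n\rceil,\qquad
T=\left\lceil\frac{4\ln(eN)}{\eta^2}\right\rceil,\qquad
\theta=\frac{\epsilon}{4IT\ln(eN)},\\
W=2ITM(N+1),\qquad \Delta=\frac4\theta\ln\frac{40W}\beta .
\end{gather*}
A standard Gumbel variable $G$ has $P(G<u)=\exp(-e^{-u})$.

\begin{algo}[$\SP(y,\mu)$]\label{alg:sp}
The vector $y\in\R^U$ is private and $\mu\in\R^U$ is public.
\begin{enumerate}
\item Set $R=U$ and $V_{+1}=V_{-1}=\emptyset$. Draw $z^{+1},z^{-1}\in\R^U$ with
independent coordinates, each equal to $j/\theta$ with probability $(1-1/N)N^{-j}$ for
$j=0,1,2,\dots$
\item Sweep over all $(f,\sigma)\in\mathcal F\times\{+1,-1\}$ in a fixed order. If
$B=f\cap R$ is nonempty, draw a fresh standard Gumbel variable $G$. The test
\emph{fires} if
\[
\sigma\,y(B)-z^\sigma(B)+G/\theta\ \ge\ (\sigma+2\eta)\,\mu(B)+\Delta .
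\]
If it fires, move the elements of $B$ from $R$ to $V_\sigma$.
\item Repeat step 2 until a whole sweep has no firing. Return $(V_{+1},V_{-1},R)$.
\end{enumerate}
\end{algo}

\begin{algo}[Synthetic histogram]\label{alg:mw}
Set $\hat y=0$ and $a_0\equiv1$. For $i=0,\dots,I-1$:
\begin{enumerate}
\item Let $y_i(x)=a_i(x)y(x)$ and $n_i=n/2^i$. Set $\mu\equiv n_i/N$.
\item For $j=1,\dots,T$: compute $(V_{+1},V_{-1},R_j)=\SP(y_i,\mu)$ and add
$\mu\mathbf 1_{R_j}/T$ to $\hat y$. Then multiply $\mu$ by $1+\eta$ on $V_{+1}$ and by
$1-\eta$ on $V_{-1}$.
\item Set $a_{i+1}(x)=a_i(x)\cdot|\{j:x\notin R_j\}|/T$.
\end{enumerate}
Return $\hat y$.
\end{algo}

\paragraph{Step 1 - Peeling the errors:}
A round splits the universe into a part $V_{+1}$ where $\mu$ is too small, a part
$V_{-1}$ where it is too large, and a remainder on which every query is accurate.
Removing one set can make an earlier set inaccurate, which is why the sweep is repeated.

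\paragraph{Step 2 - Recursing on the peeled mass:}
A phase outputs the average of $\mu$ over the accurate remainders of its rounds. This
accounts for a public fraction of each point. The other fraction passes to the next phase.

\subsection{Technical discussion}

\paragraph{Why few rounds suffice:}
Correcting one query at a time could take about $n$ updates. The sets peeled in a round
are disjoint, so we can correct them together. A round that peels much of the data then
makes much progress in relative entropy. Hence the average round of a phase peels at
most half of the current bound $n_i$ on the mass.

\paragraph{The role of the sparse noise:}
Consider a transcript in which many tests containing $x$ were likely to fire and none
did. Slightly changing $y(x)$ changes the probability of this transcript by a large
factor. However, with probability about $1/N$ the noise $z^\sigma(x)$ suppresses all
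these tests at once. If the transcript is unlikely enough, this becomes its main
explanation, which caps the privacy loss. Only a constant number of coordinates of
$z^\sigma$ are nonzero in expectation, so accuracy is barely affected.

\subsection{Formal error and privacy analysis}

\paragraph{Proof outline:}
Lemmas~\ref{lem:sppriv} and~\ref{lem:spacc} give the privacy and accuracy of one round.
Lemma~\ref{lem:halve} shows that a phase halves the bound on the mass, and
Lemma~\ref{lem:mw} adds up the phases.

\begin{lemma}[Privacy of a round]\label{lem:sppriv}
Suppose $y,y'\in\R^U$ differ in one coordinate $x$, by at most $1$. Then the
probabilities of any sequence of test outcomes under $\SP(y,\mu)$ and $\SP(y',\mu)$
differ by a factor of at most $(eN)^{4\theta}$.
\end{lemma}

\begin{proof}
Fix the outcomes. They determine the set $B$, the sign and the right-hand side $t$ of
every test. At most one test that fired contains $x$, because $x$ leaves $R$ when such
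a test fires. The probability of the outcomes is
$\prod_\sigma\Ex\,h_\sigma(\sigma y-z^\sigma)$, where
\[
h_\sigma(v)=\prod_{\text{not fired}}\exp\big(-e^{\theta(v(B)-t)}\big)
\prod_{\text{fired}}\Big(1-\exp\big(-e^{\theta(v(B)-t)}\big)\Big)
\]
and the products run over the tests of sign $\sigma$. It suffices to show, for each
$\sigma$, each $v$ and each $u\in[0,1]$, that $\Ex\,h_\sigma(v-ue_x-z^\sigma)$ and
$\Ex\,h_\sigma(v-z^\sigma)$ are within a factor $(eN)^{2\theta}$ of each other.

Condition on the coordinates of $z^\sigma$ other than $x$. Write $Z=z^\sigma(x)$, and
let $\varphi(s)$ be the value of $h_\sigma(v-z^\sigma)$ when $Z$ is replaced by the real
number $s$. We must compare $\Ex\,\varphi(Z+u)$ with $\Ex\,\varphi(Z)$. We have
\[
\varphi(s)=\exp(-He^{-\theta s})\,\psi(s),
\]
where $H\ge0$, and $\psi(s)$ is either a positive constant or a positive constant times
$1-\exp(-H'e^{-\theta s})$ with $H'>0$. By concavity,
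$1-e^{-\kappa w}\ge\kappa(1-e^{-w})$ for $\kappa\in[0,1]$ and $w\ge0$. Hence
\[
e^{-\theta s'}\psi(s)\le\psi(s+s')\le\psi(s)\qquad\text{for all }s'\ge0 .
\]
In particular $\varphi(s+u)\ge e^{-\theta}\varphi(s)$, which gives one direction.

For the other direction, put $a=He^{-\theta s}$. Then
\[
\ln\frac{\varphi(s+u)}{\varphi(s)}\le a(1-e^{-\theta u})\le a\theta,\qquad
\ln\frac{\varphi(s+1/\theta)}{\varphi(s)}\ge a(1-1/e)-1\ge\frac a2-1 .
\]
Eliminating $a$ gives
\[
\varphi(s+u)\le e^{2\theta}\,\varphi(s)^{1-2\theta}\,\varphi(s+1/\theta)^{2\theta}.
\]
The law of $Z$ satisfies $P(Z=j/\theta)=N\cdot P(Z=(j+1)/\theta)$, so
$\Ex\,\varphi(Z+1/\theta)\le N\,\Ex\,\varphi(Z)$. Since $2\theta\le1$, H\"older's
inequality yields $\Ex\,\varphi(Z+u)\le(eN)^{2\theta}\,\Ex\,\varphi(Z)$. Both bounds are
preserved when we average over the other coordinates.
\end{proof}

\begin{lemma}[Accuracy of a round]\label{lem:spacc}
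With probability at least $1-\beta/2$, every call $\SP(y_i,\mu)$ made by
Algorithm~\ref{alg:mw} satisfies:
\begin{enumerate}
\item $y_i(V_{+1})\ge(1+2\eta)\mu(V_{+1})$ and $y_i(V_{-1})\le(1-2\eta)\mu(V_{-1})$.
\item $|y_i(f\cap R)-\mu(f\cap R)|\le2\eta\,\mu(f\cap R)+2\Delta$ for all
$f\in\mathcal F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each firing shrinks $R$, so a call makes at most $N+1$ sweeps, and there are at most $W$
tests overall. Let $u=\theta\Delta/2=2\ln(40W/\beta)$. A Gumbel variable has
$P(|G|>u)\le2e^{-u}$. For each noise vector, since $N\ge4$,
\[
\Ex\,2^{\theta z^\sigma(U)}=\left(\frac{1-1/N}{1-2/N}\right)^N\le(1+2/N)^N\le e^2 ,
\]
so $P(\theta z^\sigma(U)>u)\le e^22^{-u}$. There are $2IT\le W$ noise vectors, and the
total probability of all these events is at most $W(2e^{-u}+e^22^{-u})\le\beta/2$.

Outside these events, $|G/\theta-z^\sigma(B)|\le\Delta$ in every test. A test that fires
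then has $\sigma(y_i(B)-\mu(B))\ge2\eta\mu(B)$. Summing over the disjoint sets that make
up $V_\sigma$ gives statement 1. A test that does not fire has
$\sigma(y_i(B)-\mu(B))\le2\eta\mu(B)+2\Delta$. In the last sweep $R$ does not change and
no test fires, which gives statement 2.
\end{proof}

\begin{lemma}[Progress of a phase]\label{lem:halve}
On the event of Lemma~\ref{lem:spacc}, $y_i(U)\le n_i$ for all $i\le I$, where
$y_I=a_Iy$ and $n_I=n/2^I$.
\end{lemma}

\begin{proof}
The claim holds for $i=0$. Assume it for $i$, and consider the potential
\[
\Phi(\mu)=\sum_{x\in U}\Big(y_i(x)\ln\frac{y_i(x)}{\mu(x)}-y_i(x)+\mu(x)\Big)\ge0 .
\]
At the start of the phase $y_i(x)/\mu(x)\le N$, so $\Phi\le n_i\ln(eN)$. By statement 1
of Lemma~\ref{lem:spacc}, the updates on $V_{+1}$ and $V_{-1}$ change $\Phi$ by
\begin{align*}
-y_i(V_{+1})\ln(1+\eta)+\eta\mu(V_{+1})
&\le-y_i(V_{+1})\Big(\frac\eta{1+\eta}-\frac\eta{1+2\eta}\Big)
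\le-\frac{\eta^2}2\,y_i(V_{+1}),\\
-y_i(V_{-1})\ln(1-\eta)-\eta\mu(V_{-1})
&\le-y_i(V_{-1})\Big(\frac\eta{1-2\eta}-\frac\eta{1-\eta}\Big)
\le-\frac{\eta^2}2\,y_i(V_{-1}).
\end{align*}
Thus round $j$ decreases $\Phi$ by at least $\eta^2y_i(U\setminus R_j)/2$, and
\[
y_{i+1}(U)=\frac1T\sum_{j=1}^Ty_i(U\setminus R_j)
\le\frac{2n_i\ln(eN)}{T\eta^2}\le\frac{n_i}2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:mw}
Algorithm~\ref{alg:mw} is $\epsilon$-DP and runs in time $(nMN)^{O(1)}$. With probability
at least $1-\beta/2$, all $f\in\mathcal F$ satisfy
\[
|\hat y(f)-y(f)|\le\gamma\,y(f)
+O\!\left(\frac{\log^2n\,\log^2N\,\log(nMN/\beta)}{\epsilon\gamma^2}\right).
\]
\end{lemma}

\begin{proof}
The vectors $a_i\in[0,1]^U$, $\mu$ and $\hat y$ are functions of the earlier test
outcomes. Given those outcomes, one data point changes one coordinate of $y_i$ by at most
$1$. By Lemma~\ref{lem:sppriv} and composition, the privacy parameter is
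$IT\cdot4\theta\ln(eN)=\epsilon$. The running time follows from the bound $W$ on the
number of tests and from $\gamma\ge1/n$.

In phase $i$ we have $y_i-y_{i+1}=\frac1T\sum_jy_i\mathbf 1_{R_j}$. Average statement 2 of
Lemma~\ref{lem:spacc} over the rounds of each phase, and sum over the phases. This gives
\[
|(y-y_I)(f)-\hat y(f)|\le2\eta\,\hat y(f)+2I\Delta .
\]
By Lemma~\ref{lem:halve}, $y_I(U)\le1$. Using $\hat y(f)\le y(f)+|\hat y(f)-y(f)|$ and
$2\eta\le1/2$, we obtain $|\hat y(f)-y(f)|\le4\eta\,y(f)+4I\Delta+2$. Substituting the
parameters proves the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Draw $(\pi,Y)$ as in Lemma~\ref{lem:fold}. Let $U=\Z_N$ and
$\mathcal F=\{u+Y:u\in\Z_N\}$, and let $y$ be the histogram of $\pi(D)$. Run
Algorithm~\ref{alg:mw}, and publish $\pi$ together with the table of the $N$ values
$\hat y(u+Y)$. This is $\epsilon$-DP for every choice of $(\pi,Y)$.

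Answer a query by looking up $\ans(q)=\hat y(\pi(q)+Y)$. With probability at least
$1-\beta/2$, statements 1 and 2 of Lemma~\ref{lem:fold} give
\[
\cnt(q,1)\le y(\pi(q)+Y)\le\cnt(q,1+\alpha).
\]
The error and time bounds now follow from Lemma~\ref{lem:mw}, with $M\le N$ and
$\log N=O(\Lambda)$.
\end{proof}

\section{Private counting with low additive error}\label{sec:low}

Our second algorithm peels only once, and keeps no synthetic histogram. We analyse it
for an arbitrary family of buckets and then construct two such families.

\subsection{Technical discussion}

\paragraph{The $n^{\rho}$ barrier:}
If every point is stored in a single LSH bucket, the near neighbors of a query can be
spread over $n^\rho$ buckets, each too small to survive the noise. We instead let a point
lie in polynomially many buckets, so that some bucket holds a constant fraction of the near
neighbors of the query. Releasing all these counts would be far too costly. Peeling
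counts each point only in the first of its buckets that is heavy.

\paragraph{Witnesses:}
The usual pairwise guarantee of LSH does not force many near neighbors into the
\emph{same} bucket. We need a list of \emph{witness} buckets such that each near neighbor
lies in half of them. After peeling, every witness is light, so few near neighbors can
be left over. The witnesses appear only in the analysis.

\subsection{Peeling heavy buckets}

Let $B_1,\dots,B_M\subseteq\R^d$ be public buckets, and for each query $q$ let
$A(q)\subseteq\{1,\dots,M\}$ be a public set of labels. In this section
\[
\eta=\gamma/3,\qquad p=\epsilon/2,\qquad
\ell=\ln\big((M+4)/\beta'\big),\qquad\tau=\ell+\ell/\eta,
\]
where $\beta'$ is a failure probability.

\begin{algo}[$\HP$]\label{alg:hp}\leavevmode
\begin{enumerate}
\item Form $S$ by keeping each point of $D$ independently with probability $p$. All points
of $S$ start unassigned.
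\item For $b=1,\dots,M$: let $m_b$ be the number of unassigned points of $S$ in $B_b$, and
let $\hat m_b=m_b+Z_b$, where $Z_b$ has density $e^{-|z|}/2$. If $\hat m_b\ge\tau$, the
bucket \emph{fires}: publish $(b,\hat m_b)$ and assign these $m_b$ points to $b$.
\item On query $q$, return $\ans(q)=\frac1p\sum_{b\in A(q)\text{ fired}}\hat m_b$.
\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:hppriv}
$\HP$ is $\epsilon$-DP.
\end{lemma}

\begin{proof}
Fix an output, and let $P_S$ be its density when step 2 is run on $S$. The output determines
the tests in which any given point is counted. An extra point $x$ increases $m_b$ by one for
some buckets that did not fire, which makes those outcomes less likely. It also increases
$m_b$ by one for at most one bucket that fired, which multiplies the density by at most $e$.
So $P_{S+x}\le eP_S$.

Let $Q_D=\Ex_SP_S$ be the density for the whole algorithm. Then
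$Q_{D+x}=(1-p)Q_D+p\,\Ex_SP_{S+x}$, and so
\[
e^{-\epsilon}Q_D\le(1-p)Q_D\le Q_{D+x}\le(1+(e-1)p)Q_D\le e^\epsilon Q_D .\qedhere
\]
\end{proof}

\begin{definition}\label{def:serve}
The buckets \emph{serve} $(D,q)$ if there are a set $G$ containing at least a $1-\eta$
fraction of the near points of $D$, and a nonempty list of witness buckets, such that:
\begin{enumerate}
\item[(a)] every point of $G$ lies in at least half of the witnesses;
\item[(b)] every bucket that contains a point of $G$ has its label in $A(q)$;
\item[(c)] no bucket with label in $A(q)$ contains a far point of $D$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:hpacc}
If the buckets serve $(D,q)$, then with probability at least $1-\beta'$,
\[
(1-\gamma)\,\cnt(q,1)-E\le\ans(q)\le(1+\gamma)\,\cnt(q,c)+E,
\qquad E=\frac{48\ell}{\epsilon\gamma}.
\]
\end{lemma}

\begin{proof}
Let $X$ be either $G$ or the set of points of $D$ within distance $c$ of $q$. By Bernstein's
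inequality, except with probability $2e^{-\ell}$,
\begin{equation}\label{eq:bern}
\big||S\cap X|-p|X|\big|\le\sqrt{2p|X|\ell}+2\ell/3\le\eta p|X|+2\ell/\eta .
\end{equation}
Also $|Z_b|\le\ell$ for all $b$, except with probability $Me^{-\ell}$. Assume all of these
bounds, which fail with total probability at most $\beta'$.

A bucket that fires has $m_b\ge\ell/\eta$, so $|\hat m_b-m_b|\le\eta m_b$. Hence $p\,\ans(q)$
lies between $(1-\eta)m$ and $(1+\eta)m$, where $m$ is the number of points assigned to labels
in $A(q)$.

A bucket that does not fire has $m_b<\tau+\ell\le3\ell/\eta$. So at the end every bucket holds
at most $3\ell/\eta$ unassigned points of $S$. By (a) and double counting, at most $6\ell/\eta$
points of $S\cap G$ are unassigned. By (b), $m\ge|S\cap G|-6\ell/\eta$. By (c), $m$ is at most
the number of points of $S$ within distance $c$ of $q$. Together with \eqref{eq:bern}, this gives
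\[
(1-\eta)^3\,\cnt(q,1)-\frac{8\ell}{p\eta}\le\ans(q)\le(1+\eta)^2\,\cnt(q,c)+\frac{8\ell}{p\eta},
\]
which implies the claim.
\end{proof}

\subsection{Bucket construction}

We now construct buckets that can be listed quickly. Fix $c\ge22$, and let $n\to\infty$. Put
\[
\xi=\frac2{c^2}\le\frac1{242},\quad L=\lceil1/\xi\rceil,\quad\lambda=\frac{\ln n}L,\quad
t=\sqrt{24\lambda},\quad K=\lceil e^{(12+61\xi)\lambda}\rceil,\quad k=\lceil8c^4\ln n\rceil .
\]
Draw $\omega_1,\dots,\omega_k$ independently from $N(0,\xi I_d)$, and map each point to the unit
vector
\[
\phi(x)=k^{-1/2}\big(\cos\langle\omega_i,x\rangle,\ \sin\langle\omega_i,x\rangle\big)_{i\le k}.
\]
Draw $L$ blocks of $K$ independent standard Gaussian vectors $g_{l,j}\in\R^{2k}$, called
\emph{filters}. There are $M=K^L\le2^Ln^{13}$ labels $(j_1,\dots,j_L)$. Define
\begin{align*}
B_{(j_1,\dots,j_L)}&=\{x:\langle g_{l,j_l},\phi(x)\rangle\ge t\text{ for all }l\},\\
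A(q)&=\{(j_1,\dots,j_L):\langle g_{l,j_l},\phi(q)\rangle\ge(1-5\xi)t\text{ for all }l\}.
\end{align*}

\begin{lemma}\label{lem:lsh}
For fixed $D$ and $q$, these buckets serve $(D,q)$ except with probability
$O_c(n^{-2}+n^{-70/c^4}/\eta)$. In expectation, a point lies in at most $2^Ln^{61\xi}$ buckets,
and $|A(q)|\le2^Ln^{181\xi}$.
\end{lemma}

\begin{proof}
For a standard normal $Z$ we use $P(Z\ge s)\le e^{-s^2/2}$ for $s\ge0$, and
$P(Z\ge s)=e^{-(1+o(1))s^2/2}$ as $s\to\infty$. The two expectations are at most
$(Ke^{-12\lambda})^L$ and $(Ke^{-12(1-10\xi)\lambda})^L$, which gives the stated bounds.

The correlation $\varrho_x=\langle\phi(x),\phi(q)\rangle$ is an average of $k$ independent
cosines with mean $e^{-\|x-q\|^2/c^2}$. By Hoeffding's inequality, except with probability
$2n^{-3}$, it is within $1/c^2$ of its mean for all $x\in D$. Fix such a $\phi$. Then
$\varrho_x\ge1-\xi$ for near points and $\varrho_x\le1/2$ for far points.

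\emph{Condition (a).} Call a filter $g$ good if $\langle g,\phi(q)\rangle\ge(1+2\xi)t$. Since
$12(1+2\xi)^2\le12+60\xi$, a block contains at least $e^{(\xi-o(1))\lambda}=n^{\Omega_c(1)}$ good
filters in expectation. By a Chernoff bound, except with probability $Ln^{-3}$, each block
contains at least $J=\lceil24\ln n\rceil$ of them. For $j\le J$, let the $j$th witness use the
$j$th good filter of every block.

Condition on all the values $\langle g,\phi(q)\rangle$. For a near point $x$ and a good filter $g$,
\[
\langle g,\phi(x)\rangle=\varrho_x\langle g,\phi(q)\rangle+\sqrt{1-\varrho_x^2}\,Z_g
\ge t+\xi t/2-|Z_g| ,
\]
where the $Z_g$ are independent standard normals. As $t\to\infty$, this is at least $t$ with
probability at least $1-1/(4L)$. So $x$ lies in each witness with probability at least $3/4$,
independently across witnesses. By Hoeffding's inequality it misses more than half of them with
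probability at most $e^{-J/8}\le n^{-3}$. Thus (a) holds for all near points, except with
probability $O_c(n^{-2})$.

\emph{Condition (b).} Call a near point $x$ stray if some filter has
$\langle g,\phi(x)\rangle\ge t$ and $\langle g,\phi(q)\rangle<(1-5\xi)t$. Given
$\langle g,\phi(x)\rangle\ge t$, the variable $\langle g,\phi(q)\rangle$ is at least $(1-\xi)t$
plus an independent centered normal of variance at most $2\xi$. So the second event has
conditional probability at most $e^{-(4\xi t)^2/(4\xi)}=e^{-96\xi\lambda}$. Hence $x$ is stray with
probability at most
\[
LK\,e^{-12\lambda}e^{-96\xi\lambda}\le2Le^{-35\xi\lambda}\le2Ln^{-70/c^4},
\]
where we used $L\le2/\xi$. Let $G$ be the set of near points that are not stray. It satisfies (b).
By Markov's inequality it contains a $1-\eta$ fraction of the near points, except with probability
$2Ln^{-70/c^4}/\eta$.

\emph{Condition (c).} Suppose that a far point $x$ lies in a bucket with label in $A(q)$. Then every
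block has a filter with $\langle g,\phi(x)+\phi(q)\rangle\ge2(1-5\xi)t$. This inner product has
variance at most $3$, so one filter satisfies the inequality with probability at most
$e^{-16(1-5\xi)^2\lambda}\le e^{-(16-160\xi)\lambda}$. The blocks are independent, so the
probability for $x$ is at most
\[
\big(Ke^{-(16-160\xi)\lambda}\big)^L\le2^Ln^{-4+221\xi}\le2^Ln^{-3}.
\]
A union bound over the far points completes the proof.
\end{proof}

\subsection{Error and running time analysis}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
In both parts the buckets are drawn independently of the data and published, so privacy follows from
Lemma~\ref{lem:hppriv}.

(i) Apply Lemma~\ref{lem:fold} with $\alpha=\min\{1,(c-3)/3\}$. For $u\in\Z_N$ let
$B_u=\pi^{-1}(u+Y)$, and let $A(q)=\pi(q)+Y-Y$. Suppose the conclusions of that lemma hold, and let $G$
be the set of all near points. Each $x\in G$ has $\pi(x)\in\pi(q)+Y$. So the single witness
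$B_{\pi(q)}$ gives (a), and $\pi(x)\in u+Y$ implies $u\in A(q)$, which is (b). If $x\in B_u$ with
$u\in A(q)$, then $\pi(x)-\pi(q)\in Y+Y-Y$, so $x$ is not far, which is (c).
Lemma~\ref{lem:hpacc} with $\beta'=\beta/2$ gives the result, since $M=N=(n/\beta)^{O_c(1)}$.

(ii) Use the buckets of Lemma~\ref{lem:lsh} and $\beta'=n^{-2}$. Then $\ell=O(\log n)$ for large $n$.
Since $\gamma\ge n^{-1/c^4}$, the total failure probability is at most $n^{-1/c^4}$ for large $n$, and
Lemma~\ref{lem:hpacc} gives the error bound.

It remains to run $\HP$ without visiting all $M$ buckets. For each point of $S$ we compute $\phi$,
evaluate the $LK\le2Ln^{13\xi}$ filters, and list the buckets that contain it. We sort these lists by
label and run step 2 on the buckets that occur. Every other bucket has $m_b=0$, assigns no point, and
fires independently with probability $e^{-\tau}/2$. If it fires, its value is $\tau$ plus a standard
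exponential variable. We sample such firings by skipping through all labels with geometric gaps and
discarding the labels that occur in the lists. The expected number of stops is at most
$Me^{-\tau}\le1$, and the output has exactly the required distribution.

The fired buckets are stored sorted by label. A query evaluates $\phi$ and the filters, and looks up
each label of $A(q)$. The expected times now follow from Lemma~\ref{lem:lsh}.
\end{proof}

\section{Lower bounds}\label{sec:lb}

We first record the standard argument that shows Theorem~\ref{thm:low} to be tight.

\begin{lemma}\label{lem:logLB}
Every $\epsilon$-DP $(c,\gamma,E,\beta)$-counter with $\gamma,\beta\le1/2$ has
$4E+1\ge\min\{n,\ \epsilon^{-1}\ln(1/(2\beta))\}$.
\end{lemma}

\begin{proof}
Let $m=\lfloor4E\rfloor+1$ and suppose $m\le n$. The event $\ans(q)>E$ has probability at most $\beta$
on the empty data set. On $m$ copies of $q$ it has probability at least $1/2$, since $m/2-E>E$. Privacy
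gives $1/2\le e^{\epsilon m}\beta$.
\end{proof}

For Theorem~\ref{thm:lb} we embed a point--line incidence structure so that every distance from a query
to a data point is either exactly $r$ or more than $1.002\,r$. Write $\odot$ for the coordinate-wise
product, and let $\mathbb F=\mathbb F_{256}$.

\begin{lemma}[Algebraic geometry codes, \cite{GS,Sti}]\label{lem:AG}
For infinitely many $s$ there are linear codes $C,C'\subseteq\mathbb F^s$ such that $a\odot u\in C'$ for
all $a,u\in C$, every nonzero word of $C$ or $C'$ has weight at least $3s/5$, $\dim C\ge s/10$, and
$\dim C+\dim C'\le7s/10$.
\end{lemma}

These are the evaluation codes of a divisor of degree $\lfloor s/5\rfloor$ and of its double, on a curve
with more than $s$ rational points and genus at most $s/14$. The Garcia--Stichtenoth tower provides such
curves.

Let $n=|C||C'|$, so that $|C|\ge n^{1/7}$. Index both \emph{points} $(u,v)$ and \emph{lines} $(a,b)$ by
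$C\times C'$. Let $A$ be the real $n\times n$ matrix with entry $1$ in row $(a,b)$ and column $(u,v)$ if
$v=a\odot u+b$, and $0$ otherwise.

\begin{lemma}\label{lem:spec}
$A$ has rank at least $n/2$, and its nonzero singular values are at least $\sqrt{|C|}$.
\end{lemma}

\begin{proof}
Taking the Fourier transform over the additive group $C'$ splits $A$ into blocks
$A_\chi[a,u]=\chi(a\odot u)$, one for each character $\chi$. Let $K_\chi$ be the subgroup of those
$a\in C$ for which $\chi$ is trivial on $a\odot C$. Then
$(A_\chi A_\chi^*)[a,a']=|C|\cdot\mathbf 1[a-a'\in K_\chi]$. This matrix has $|C|/|K_\chi|$ nonzero
eigenvalues, each equal to $|C||K_\chi|$.

The supports of two nonzero words of $C$ intersect. So for $a\ne0$ the subgroup $a\odot C$ has size
$|C|$, and a uniformly random $\chi$ is trivial on it with probability $1/|C|$. Thus $\Ex|K_\chi|\le2$.
By Jensen's inequality the rank is $n\,\Ex[1/|K_\chi|]\ge n/2$.
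\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Use $s$ blocks of coordinates, each indexed by $\mathbb F^2$, so that $d=O(\log n)$. In block $i$, map the
point $(u,v)$ to the indicator vector of $(u_i,v_i)$. Map the line $(a,b)$ to the indicator vector of
$\{(w,a_iw+b_i):w\in\mathbb F\}$. Block $i$ contributes $255$ to the squared distance if $v_i=a_iu_i+b_i$,
and $257$ otherwise. Since $v-a\odot u-b\in C'$, incident pairs have squared distance $r^2=255s$, and all
other pairs have squared distance at least $255s+6s/5>(1.002\,r)^2$. Scale so that $r=1$.

Choose $y\in\{0,1\}^n$ uniformly, and let $D$ consist of the points selected by $y$. Query all $n$ lines.
With probability at least $19/20$, the answer vector $o$ satisfies $\|o-Ay\|_\infty\le E$. Let
$y'\in\{0,1\}^n$ minimize $\|o-Ay'\|_\infty$, and let $\Pi$ be the orthogonal projection onto the row space
of $A$. Set
\[
\bar y=y-\tfrac12\mathbf 1,\qquad w=\Pi\big(y'-\tfrac12\mathbf 1\big)=\Pi\bar y+\Pi(y'-y).
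\]
Then $w$ is a private function of $D$, and $\|w\|\le\sqrt n/2$.

Suppose $E\le\sqrt{|C|}/40$. When the answers are accurate, $\|A(y'-y)\|\le2E\sqrt n$, so
Lemma~\ref{lem:spec} gives $\|\Pi(y'-y)\|\le\sqrt n/20$. In all cases $\|\Pi(y'-y)\|\le\sqrt n$. Since
$\Ex\|\Pi\bar y\|^2\ge n/8$ and $\|\bar y\|=\sqrt n/2$,
\[
\Ex\langle w,\bar y\rangle\ge\frac n8-\frac n{40}-\frac n{40}=0.075\,n .
\]

On the other hand, fix a coordinate $x$, and let $\Ex_j$ denote expectation given $y_x=j$. Apply privacy to
the positive and negative parts of $w_x$, which are at most $\sqrt n/2$. This gives
\[
\Ex[w_x\bar y_x]=\frac{\Ex_1w_x-\Ex_0w_x}4\le\frac{e^\epsilon-1}2\,\Ex|w_x|+\frac{\delta\sqrt n}4 .
\]
Summing over $x$ and using $\|w\|_1\le n/2$, we get
$\Ex\langle w,\bar y\rangle\le(e^{0.1}-1+0.1)\,n/4<0.06\,n$, a contradiction. Therefore
$E>\sqrt{|C|}/40\ge n^{1/14}/40$.
\end{proof}

\end{document}
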